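\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\col}{\,{:}\,}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\Abar}{\overline{A}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Rational functions with a common composite}
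\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1$ and $f_2$ be rational functions of degree at most $d$ over an
algebraically closed field $K$ of any characteristic, and suppose that
$K(f_1)\cap K(f_2)\ne K$. We determine a generator of this intersection, up
to a right composition factor whose degree is bounded in terms of $d$ alone.
Just three unbounded families occur, coming from dihedral groups, affine
groups, and the groups $\PSL_2(q)$ and $\PGL_2(q)$. This follows from an
analogue of Jordan's theorem for finite correspondences on curves, which is
uniform in the characteristic and allows wild ramification. As applications,
we decide the existence of a common composite over every finitely generated
field, and in large characteristic we find the exact maximal degree of a
minimal common composite of two polynomials of given degrees.
\end{abstract}

\maketitle

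\section{Introduction}

Let $K$ be a field of characteristic $p\ge0$, and let $f_1,f_2\in K(x)$ be
nonconstant. A \emph{common composite} of $f_1$ and $f_2$ is a nonconstant
element $u(f_1)=v(f_2)$ of $K(f_1)\cap K(f_2)$. If one exists then, by
L\"uroth's theorem, those of least degree are the generators of this
intersection; we call them \emph{minimal}. The subject of this paper is how a
minimal common composite can have large degree when $f_1$ and $f_2$ have small
degree.

For complex polynomials this cannot happen, by the work of Ritt \cite{Ritt}.
Beals, Wetherell and Zieve \cite{BWZ} showed that it does happen for
polynomials in characteristic $p$, and asked what bounds survive there. For
rational functions it happens already over $\bC$, and Pakovich \cite{Pak2}
identifies this as the main obstacle to deciding whether a common composite
exists. Here are three examples. We write $\ord_e(p)$ for the multiplicative
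order of $p$ modulo $e$.
\begin{itemize}
\item If $\zeta$ is a primitive $n$-th root of unity, then $x+1/x$ and
$x+\zeta/x$ have the minimal common composite $x^n+x^{-n}$.
\item If $p>0$ and $a_1,a_2>1$ are prime to $p$, then $x^{a_1}$ and
$(x-1)^{a_2}$ have the minimal common composite $(x^q-x)^e$, where
$e=\lcm(a_1,a_2)$ and $q=p^{\ord_e(p)}$. This is due to Bremner and Morton
\cite{BM}; see \cite[Prop.~4.2]{BWZ}.
\item The functions $x-1/x$ and $(x^3-3x-1)/(x^2+x)$ generate the fields fixed
by $x\mapsto-1/x$ and $x\mapsto-1/(x+1)$. If $p\ge5$ then these two maps
generate $\PSL_2(p)$, so a minimal common composite has degree $p(p^2-1)/2$.
\end{itemize}
Our main result says that, up to bounded degree, every example is of one of
these three kinds.

\begin{theorem}
\label{intro1}
For each $d$ there is a computable number $B$, independent of the field and of
its characteristic, with the following property. If $K$ is algebraically
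closed, and $f_1,f_2\in K(x)$ have degree at most $d$ and have a common
composite, then they have a minimal common composite $\phi\circ\psi$ such that
$\deg(\psi)\le B$ and one of the following holds:
\begin{enumerate}
\item[\rm 1.] $\phi=x$;
\item[\rm 2.] $\phi=x^n+x^{-n}$, where $p\nmid n$;
\item[\rm 3.] $p>0$ and $\phi=(x^q-x)^e$, where $e=\lcm(a_1,a_2)$ and
$q=p^{\ord_e(p)}$ for certain divisors $a_i>1$ of $\deg(f_i)$ which are prime
to $p$; moreover $\psi^{a_1}\in K(f_1)$ and $(\psi-1)^{a_2}\in K(f_2)$;
\item[\rm 4.] $p>0$ and, for some $\theta\in K(x)$ of degree at most $B$ and
some power $q$ of $p$, the function $\phi\circ\theta$ generates the subfield
of $K(x)$ fixed by $\PSL_2(q)$ or $\PGL_2(q)$.
\end{enumerate}
\end{theorem}

No tameness or separability is assumed. We deduce this from
Theorem~\ref{main}, which concerns an arbitrary finite equivalence relation on
a curve of bounded genus that is generated by a correspondence of bounded
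degree. It says that either the classes have bounded size or, after a map of
bounded degree, the relation comes from a finite group acting on a curve of
genus at most one. This is reminiscent of Jordan's theorem on finite linear
groups, and it has the following arithmetic consequence.

\begin{theorem}
\label{intro2}
Let $K$ be a finitely generated field. A minimal common composite of two
elements of $K(x)$ of degree at most $d$ has degree bounded by a computable
function of $K$ and $d$. For $K=\F_q$ the bound can be taken to be $q^{c}$,
where $c$ depends only on $d$. There is an algorithm which decides whether two
given elements of $K(x)$ have a common composite.
\end{theorem}

Now consider polynomials of degrees $n_1,n_2>1$, and put $L=\lcm(n_1,n_2)$.
In characteristic $p>0$, a minimal common composite has degree $Lp^s$ for some
$s\ge0$ \cite[Thm.~4.1]{BWZ}. Let $N(n_1,n_2,p)$ be the supremum of these
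degrees, taken over all fields of characteristic $p$. In \cite[\S4]{BWZ} it is
asked whether $s$ can be bounded, and what the values of $N(n_1,n_2,p)$ are.
The only value found there is $N(2,2,p)=2p$.

\begin{theorem}
\label{intro3}
The exponent $s$ is bounded in terms of $n_1$ and $n_2$. For all primes $p$
which are sufficiently large in terms of $n_1$ and $n_2$, we have
\[
N(n_1,n_2,p)=L\,p^{\ord_L(p)}.
\]
\end{theorem}

For these primes we also describe all pairs with $s>0$
(Theorem~\ref{poly}). Those with $s=0$ are listed in \cite[Thm.~5.1]{BWZ}.

Finite correspondences have been studied by Fried \cite{Fried}, Krishnamoorthy
\cite{Kr}, Bella\"iche \cite{Bel}, and Piene and Shapiro \cite{PiSh}, among
others. These papers relate the finiteness of orbits to the existence of an
invariant function, or study what happens when there is no such function. For
a self-correspondence they do not bound its degree in terms of the
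correspondence. Pakovich \cite{Pak2} describes the complex pairs for which the
degree is as small as possible, when one of the two maps is Galois. Results of
Beals and Zieve on rational functions over $\bC$ and on polynomials over any
field were announced in \cite{Zieve}; we have not seen their statements.

In the presence of wild ramification, the Riemann--Hurwitz formula gives
little control over a cover. Our proof makes no attempt to analyze the
ramification. It combines Castelnuovo's inequality and Stichtenoth's bound on
automorphism groups with the normal structure of the monodromy group. It
depends on the classification of finite simple groups. The resulting value of
$B$ is very large, and we say nothing about the pairs in case 1 of
Theorem~\ref{intro1}.

The paper is arranged as follows. Section~\ref{sec red} translates the problem
into group theory, and Section~\ref{sec simple} proves what we need about
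simple groups. In Section~\ref{sec genus} we show that a normal subgroup of
the monodromy group with large orbits yields a quotient of genus at most one.
Section~\ref{sec min} treats minimal normal subgroups. We prove
Theorem~\ref{intro1} in Section~\ref{sec main}, and the last two sections
contain the proofs of Theorems~\ref{intro2} and~\ref{intro3}.

\section{Reduction to a Problem About Finite Groups}
\label{sec red}

A \emph{function field} over $K$ will mean the function field of a
geometrically integral curve. Let $F$ be a function field, let $F_1,\dots,F_m$
be subfields of finite index which contain $K$, and put
$F_0=F_1\cap\dots\cap F_m$. Then either $F_0=K$ or $[F\col F_0]$ is finite.

\begin{lemma}
\label{reduce}
Suppose $F_0\ne K$.
\begin{enumerate}
\item If $K'/K$ is algebraic, then $\bigcap_{i\ge1} F_iK'=F_0K'$ and
$[FK'\col F_0K']=[F\col F_0]$.
\item Suppose $K$ is perfect and $p>0$. Write $F_i=E_i^{p^{t_i}}$ with $F/E_i$
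separable, and put $t=\max t_i$ and $E_0=\bigcap_{i\ge1}E_i$. Then $F/E_0$ is
separable and $F_0=E_0^{p^t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part holds because $FK'=F\otimes_KK'$. For the second, note that if
$z\in F$ and $z^p\in E_0$ then $z$ lies in every $E_i$, hence in $E_0$. Since
$E_0$ is not perfect, it follows that $E_0\not\subseteq F^p$, so $F/E_0$ is
separable. The same observation shows that $E_0\cap F^{p^t}=E_0^{p^t}$, and
clearly $E_0^{p^t}\subseteq F_0\subseteq E_0\cap F^{p^t}$.
\end{proof}

Since $p^t\le\max[F\col F_i]$, we may concentrate on the case where $K$ is
algebraically closed and $F/F_0$ is finite and separable. In that case let
$\Omega$ be the Galois closure of $F/F_0$, and put
\begin{equation}
\label{setup}
G=\Gal(\Omega/F_0),\quad H=\Gal(\Omega/F),\quad A_i=\Gal(\Omega/F_i),\quad
S=\bigcup_{i=1}^m A_i.
\end{equation}
Then $S$ generates $G$. We isolate the relevant property of $S$.

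\begin{definition}
A subgroup $H$ of a finite group $G$ has \emph{valency at most $d$} if $G$ has
a generating set $S$ such that $H\subseteq S=S^{-1}=HSH$ and $|S|\le d|H|$.
Given $S$, we put $S^0=H$ and
\[
H_r=\bigcap_{y\in S^r}yHy^{-1}\qquad(r\ge0).
\]
\end{definition}

In \eqref{setup}, the group $H$ has valency at most $\sum_{i\ge1}[F\col F_i]$.
In general $S$ defines a connected $G$-invariant graph on $G/H$, and $H_r$ is
the pointwise stabilizer of a ball of radius $r$. Recall that the \emph{core}
of $H$ is the intersection of its conjugates.

\begin{lemma}
\label{basic}
Suppose $H$ has valency at most $d$ in $G$.
\begin{enumerate}
\item $H_r$ is a normal subgroup of $H$ of index at most $(d^r)!$, and
$H_{r+1}\le sH_rs^{-1}$ for $s\in S$. If $H_r=H_{r+1}$ then $H_r$ is the core
of $H$.
\item A subgroup of index $n$ in $H$ has valency at most $dn$ in $G$. If
$M\trianglelefteq G$, then $HM/M$ has valency at most $d$ in $G/M$. If
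$[G\col G']=k$, then $H\cap G'$ has valency at most $d^{2k-1}$ in $G'$.
\item If $H$ has trivial core, then every simple section of $H$ is a section
of $\Sym(d)$. In particular, the primes dividing $|H|$ are at most $d$.
\item If $H$ has trivial core and $G$ has an abelian normal subgroup $A$ of
index $k$, then $|H|\le k\,(d^{k-1})!$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H_r$ is the kernel of the action of $H$ on the set $S^r/H$, which
has at most $d^r$ elements. Also $H_{r+1}=\bigcap_{s\in S}sH_rs^{-1}$. This
gives (1). For (2), use the generating sets $S$, $SM/M$ and $S^{2k-1}\cap G'$;
the last one generates $G'$ by Schreier's lemma. For (3), note that
$H_{r+1}=\bigcap_{y\in S^r}yH_1y^{-1}$, so $H_r/H_{r+1}$ embeds in a direct
power of $H/H_1\le\Sym(d)$. In (4) we have $G=AS^{k-1}$, and
$A\cap yHy^{-1}$ depends only on the coset $Ay$. Thus $A\cap H_{k-1}$ lies in
every conjugate of $H$, so it is trivial, and $|H_{k-1}|\le k$.
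\end{proof}

From now on, \emph{bounded} means bounded by a computable function of the
numerical parameters in the statement at hand, and \emph{large} means larger
than a suitable such function. These functions do not depend on $K$ or $p$
unless we say so.

\section{Almost Simple Groups}
\label{sec simple}

In this section $T$ is a nonabelian finite simple group. We use the
classification, along with standard facts about orders and automorphisms
\cite[Chs.~2 and 5]{KL}. In particular $|\Aut(T)|\le|T|^2$, and
$[\Aut(T)\col T]=|T|^{o(1)}$ as $|T|\to\infty$.

\begin{lemma}
\label{primes}
If $|T|$ is large in terms of $d$, then the largest divisor of $|T|$ having no
prime factor $\le d$ is at least $|T|^{1/3}$.
\end{lemma}

\begin{proof}
The primes $\le d$ contribute at most $(d!)^m$ to $m!$, which settles the
alternating groups. Let $T$ be of Lie type of rank $\rho$ over $\F_q$, in
characteristic $\ell$. The $\ell$-part of $|T|$ lies between $|T|^{1/3}$ and
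$|T|^{1/2}$, so we may assume $\ell\le d$. The rest of $|T|$ divides a product
of $O(\rho)$ numbers $\ell^j-1$ with $j=O(\rho\log q)$. For a prime $r\le d$,
the $r$-part of $\ell^j-1$ is $O_d(j)$. As $\log|T|\gg\rho^2\log q$, the
primes $r\le d$ other than $\ell$ contribute only $|T|^{o(1)}$ to $|T|$.
\end{proof}

\begin{proposition}
\label{almost}
Suppose $T\le A\le\Aut(T)$, and let $R$ be a subgroup of $A$ of valency at
most $d$ which does not contain $T$.
\begin{enumerate}
\item If $T$ is of Lie type of rank at most $\rho$, then $|R\cap T|$ is
bounded in terms of $d$ and $\rho$.
\item If $|T|$ is large in terms of $d$, then $|R|\le|T|^{1/10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The core of $R$ is trivial, so Lemma~\ref{basic}(3) applies to $R$.

For (1), note that $T$ has a faithful linear representation of bounded
dimension. Centralizers in $T$ are intersections of $T$ with subalgebras of a
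matrix algebra, so chains of centralizers have bounded length. Put
$J_r=R_r\cap T$, and let $Q_r$ be the Fitting subgroup of $J_r$. For $r\ge1$
and $s\in S$ we have $J_{r+1}\le sJ_rs^{-1}\le R$, and
$J_{r+1}\trianglelefteq R$. Hence $Q_{r+1}\le sQ_rs^{-1}$, so that
\[
C_T(Q_{r+1})\ge s\,C_T(Q_r)\,s^{-1}.
\]
Taking $s=1$, we see that $C_T(Q_r)=C_T(Q_{r+1})$ for some bounded $r\ge1$.
This group is then normalized by $S$, so it is $1$ or $T$. It contains the
center of the nilpotent group $Q_r$, so in both cases $Q_r=1$. Thus the socle
of $J_r$ is a product of nonabelian simple groups, each of order at most $d!$.
Their number is bounded, since the centralizers of the partial products form a
strictly decreasing chain. As $J_r$ acts faithfully on its socle, $|J_r|$ is
bounded, and (1) follows.

For (2), if $T$ is alternating of large degree $m$ then $|R|\le(d!)^m$, which
suffices. In view of (1), it remains to treat classical groups whose natural
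module $V$ has large dimension $m$ over its field $\F_u$. Here
$|T|\ge u^{m^2/5}$, so it is enough to show that $|R|\le u^{cm}$ with $c$
bounded in terms of $d$. After passing to a subgroup of index at most $2$ and
increasing $d$, we may assume $A\le\mathrm{P\Gamma L}(V)$. Replace $A$, $R$
and $S$ by their preimages in $\mathrm{\Gamma L}(V)$.

For $J\le A$, a subspace $W\subseteq V$ and a real number $\lambda\ge0$, put
\[
\mu_J(W,\lambda)=\lambda\dim W+\log|C_J(W)|,
\]
where $C_J(W)$ is the pointwise stabilizer of $W$. Let $J'\le J$. The groups
$C_{J'}(W')$ and $C_J(W)$ lie in $C_J(W\cap W')$, and their intersection is
$C_{J'}(W+W')$. Therefore
\begin{equation}
\label{super}
\mu_{J'}(W+W',\lambda)+\mu_J(W\cap W',\lambda)\ge
\mu_{J'}(W',\lambda)+\mu_J(W,\lambda).
\end{equation}
The case $J'=J$ shows that there is a largest subspace $W_J(\lambda)$ at which
$\mu_J(\cdot,\lambda)$ attains its maximum. The general case then gives
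$W_J(\lambda)\subseteq W_{J'}(\lambda)$. Clearly
$W_{sJs^{-1}}(\lambda)=sW_J(\lambda)$.

The maximum of $\mu_J(\cdot,\lambda)$ is a piecewise linear function of
$\lambda$ with slope $\dim W_J(\lambda)$. It equals $\log|J|$ at $\lambda=0$,
and equals $\lambda m$ for all sufficiently large $\lambda$. Hence
\[
\int_0^\infty\bigl(m-\dim W_J(\lambda)\bigr)\,d\lambda=\log|J|.
\]
It follows that $W_J(\lambda)=W_{J'}(\lambda)$ outside a set of measure at
most $\log[J\col J']$. For $s\in S$, the group $R\cap sRs^{-1}$ has index at
most $d$ in both $R$ and $sRs^{-1}$, and $S$ consists of at most $d$ cosets of
$R$. So, for $\lambda$ outside a set of measure $2d\log d$, the subspace
$W_R(\lambda)$ is stable under $S$, and hence equals $0$ or $V$.

Let $W_0$ be a minimal nonzero $R$-stable subspace. Since $R$ contains the
scalars, the affine group $W_0\rtimes R/C_R(W_0)$ is primitive on $W_0$.
Babai, Cameron and P\'alfy \cite{BCP} proved that a primitive group of degree
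$n$ whose nonabelian composition factors have bounded order has order at most
$n^{c_0}$, with $c_0$ bounded. Thus $[R\col C_R(W_0)]\le u^{c_0\dim W_0}$. For
$\lambda\ge c_0\log u$ this gives $\mu_R(W_0,\lambda)\ge\mu_R(0,\lambda)$, so
$W_R(\lambda)\ne0$. Hence $W_R(\lambda)=V$ for some
$\lambda\le c_0\log u+2d\log d+1$, and then
$\log|R|=\mu_R(0,\lambda)\le\mu_R(V,\lambda)=\lambda m$.
\end{proof}

\begin{remark}
Bounds of the kind in (1) were proved by Praeger, Pyber, Spiga and Szab\'o
\cite{PPSS}; the argument above is in the spirit of the Thompson--Wielandt
theorem. Inequality \eqref{super} is a form of the measuring argument of
Chermak and Delgado \cite{CD}, and the subspaces $W_J(\lambda)$ make up a
Harder--Narasimhan filtration.
\end{remark}

\section{Genus Constraints}
\label{sec genus}

In this section and the next two, $K$ is algebraically closed and $G$ is a
finite group of $K$-automorphisms of a function field $\Omega$. For $J\le G$
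we write $g(J)$ for the genus of the fixed field $\Omega^J$. If $J\le L$ then
$g(L)\le g(J)$.

\begin{lemma}
\label{genus}
Let $J\le H\le G$ and $J\le L\le G$.
\begin{enumerate}
\item If $J$ is an intersection of conjugates of $H$, then
$g(J)<(g(H)+1)[H\col J]^2$.
\item If $[L\col J]\ge g(J)$, then $g(L)\le1$.
\item If $J\trianglelefteq L$ and $[L\col J]>75\,g(J)^4$, then $g(J)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a chain $H=J_0>\dots>J_t=J$ in which $J_i$ is the intersection
of $J_{i-1}$ with a conjugate of $H$. Put $m_i=[J_{i-1}\col J_i]$ and
$n_i=[H\col J_i]$. Castelnuovo's inequality \cite[Thm.~3.11.3]{St2} gives
\[
g(J_i)\le m_i\,g(J_{i-1})+n_i\,g(H)+(m_i-1)(n_i-1).
\]
Thus $g(J_i)/n_i\le g(J_{i-1})/n_{i-1}+(g(H)+1)(m_i-1)$. Now sum over $i$ and
use $\sum(m_i-1)\le n_t-1$. Part (2) follows from the inequality
$g(J)-1\ge[L\col J](g(L)-1)$. Part (3) holds because a curve of genus $g\ge2$
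has at most $75g^4$ automorphisms. This is due to Hurwitz when $p=0$. When
$p>0$, Stichtenoth \cite{St1} proved the bound $16g^4$ for all curves but the
Hermitian ones, which have genus $q(q-1)/2$ and $q^3(q^3+1)(q^2-1)$
automorphisms.
\end{proof}

We recall the groups which can act when the genus is at most one. In genus one,
the translations form an abelian normal subgroup of index at most $24$. In
genus zero, Dickson's classification \cite{VM} says that, for a suitable
generator $x$ of the field, a finite group of automorphisms is one of these:
\begin{itemize}
\item an \emph{affine} group, consisting of maps $x\mapsto ax+b$; it has the
form $P\rtimes C$, where the group $P$ of translations is an elementary abelian
$p$-group (trivial if $p=0$) and the group $C\le K^*$ of multipliers is cyclic;
\item the dihedral group of maps $x\mapsto\zeta x^{\pm1}$ with $\zeta^n=1$,
where $p\nmid n$;
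\item a group isomorphic to $A_4$, $S_4$ or $A_5$;
\item $\PSL_2(q)$ or $\PGL_2(q)$, where $q\ge4$ is a power of $p$.
\end{itemize}
In particular, a group acting faithfully in genus at most one has at most one
nonabelian composition factor, and has no subgroup $(\Z/\ell\Z)^4$ with
$\ell\ne p$ prime.

\begin{lemma}
\label{flat}
Suppose $\Omega$ has genus at most one, and $H\le G$ has valency at most $d$
and trivial core. Then either $|H|$ is bounded, or $G=P\rtimes C$ is affine
with $0<p\le d$ and $[H\col H\cap P]\le d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}(4) and Proposition~\ref{almost}(1), we may assume that
$G=P\rtimes C$ is affine. Put $P'=H\cap P$ and $e=[H\col P']$.

If $P'=1$, then $H$ is cyclic and fixes a point of the affine line. Should
$|H|$ exceed $d$, each $sHs^{-1}$ with $s\in S$ would meet $H$ nontrivially. It
would then have the same fixed point and order as $H$, and so equal $H$. This
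is impossible as the core is trivial.

If $P'\ne1$, then $0<p\le d$, and $P'\ne sP's^{-1}$ for some $s\in S$. Both
groups are vector spaces over the field $k$ generated over $\F_p$ by the $e$-th
roots of unity. Hence $e<|k|\le[P'\col P'\cap sP's^{-1}]\le d$.
\end{proof}

The next lemma shows that the condition of having genus at most one propagates
from a ball of fixed radius to the whole Galois closure.

\begin{lemma}
\label{local}
Let $S=S^{-1}$ generate $G$. Let $L_0\ge L_1\ge\dots\ge L_6$ be subgroups of
$G$, all normal in $L_0$, such that $L_{r+1}\le sL_rs^{-1}$ for $s\in S$ and
$r\le5$. If $g(L_6)\le1$, then $L_0$ contains a normal subgroup $M$ of $G$ with
$g(M)\le1$.
\end{lemma}

\begin{proof}
First suppose $g(L_5)=1$. For $L\le G$, let $I(L)$ be the subgroup generated
by the elements of $L$ which fix some place of $\Omega$. For $s\in S$, the
field $\Omega^{L_6}$ is unramified over the fixed fields of $L_5$ and
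$sL_5s^{-1}$, since all three fields have genus one. Hence
$I(L_5)=I(L_6)=sI(L_5)s^{-1}$. So $M=I(L_5)$ is normal in $G$, and $g(M)=1$
because $\Omega^M/\Omega^{L_5}$ is unramified.

Now suppose $g(L_5)=0$. If $L_r=L_{r+1}$ for some $r$, we can take $M=L_r$. If
$L_{r-1}/L_{r+1}$ is cyclic for some $r$, we can again take $M=L_r$, because
$L_{r+1}\le sL_rs^{-1}\le L_{r-1}$ and a subgroup of a cyclic group is
determined by its order. So assume neither of these occurs.

The group $L_0/L_5$ acts faithfully on $\Omega^{L_5}=K(x)$, and has a normal
series of length five. Hence it is affine or dihedral. It is not dihedral,
since then its normal subgroup $L_2/L_5$, having index at least $4$, would be
cyclic. So $L_0/L_5=P\rtimes C$. A normal subgroup of this group which is not
contained in $P$ must contain $P$, as one sees by taking commutators with $P$.
Since $L_0/L_2$ is not cyclic, it follows that $L_2/L_5\le P$. In particular
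$p>0$.

For a nonconstant $t$ in an algebraic closure of $\Omega$, let $\cA(t)$ be the
union of the fields $K(z)$ such that $a(z)=t$ for some separable additive
polynomial $a$. By Ore's theory \cite{Ore}, any two separable additive
polynomials satisfy $a_1\circ b_1=a_2\circ b_2$ for some separable additive
$b_1,b_2$. If $a_1(z_1)=a_2(z_2)$ and $b_1(z)=z_1$, then $b_2(z)-z_2$ is
constant, so $z_1,z_2\in K(z)$. It follows that $\cA(t)$ is a directed union of
rational function fields. It also follows that $\cA(a(t)+c)=\cA(t)$ whenever
$a$ is separable and additive and $c\in K$.

For $L_5\le J\le L_2$, the field $\Omega^J$ is generated by
$t_J=\prod_{\sigma\in J/L_5}\sigma(x)$, which is a separable additive
polynomial in $x$. So $\cA(t_J)=\cA(x)$. Moreover, if $L_5\le J'<J$ then the
pole of $t_J$ is the only place of $\Omega^J$ which ramifies in $\Omega^{J'}$.
We apply this to the pairs $L_4<L_3$ and $sL_4s^{-1}<sL_3s^{-1}$, both of which
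lie between $L_5$ and $L_2$. We find that $s(t_{L_3})$ and $t_{sL_3s^{-1}}$
generate the same field and have the same pole, so that each is a linear
polynomial in the other. Therefore $s$ preserves the field
$\cA(x)\cap\Omega$. This field has genus zero and contains $\Omega^{L_5}$, so
we can take $M$ to be the subgroup fixing it.
\end{proof}

\begin{proposition}
\label{big}
Suppose $H\le G$ has valency at most $d$, and $g(H)\le\gamma$. There is a
number $B_0>1$, depending only on $d$ and $\gamma$, such that if
$M\trianglelefteq G$ and $[MH\col H]\ge B_0$ then the core $E$ of $MH$
satisfies $g(E)\le1$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{basic}(1) and~\ref{genus}(1), we can choose $B_0>g(H_6)+1$ in
terms of $d$ and $\gamma$. Then $[MH_6\col H_6]\ge[MH\col H]>g(H_6)$, so
$g(MH_6)\le1$ by Lemma~\ref{genus}(2). Now apply Lemma~\ref{local} with
$L_r=MH_r$.
\end{proof}

\begin{remark}
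Iterating Castelnuovo's inequality as in Lemma~\ref{genus} is a known device;
see \cite[\S2]{Poonen} and \cite{NZ}. The principle that a fiber product of low
genus forces a Galois closure of genus at most one appears, over $\bC$, in work
of Pakovich \cite{Pak1}.
\end{remark}

\section{Minimal Normal Subgroups}
\label{sec min}

Proposition~\ref{big} controls the quotient by a normal subgroup with large
orbits. If that subgroup is minimal, there is no need to take a quotient.

\begin{proposition}
\label{minimal}
Suppose $H\le G$ has valency at most $d$ and trivial core, and
$g(H)\le\gamma$. There is a number $B_1$, depending only on $d$ and $\gamma$,
such that if $G$ has a minimal normal subgroup $M$ with $[MH\col H]\ge B_1$
then $\Omega$ has genus at most one.
\end{proposition}

\begin{proof}
Put $W=M\cap H$ and $n=[M\col W]$. It suffices to show that $g(H)\le1$ when
$n$ is large. For $H_6$ satisfies the same hypotheses as $H$, with larger but
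bounded values of $d$ and $\gamma$, so this weaker assertion yields
$g(H_6)\le1$. Then Lemma~\ref{local}, with $L_r=H_r$, finishes the proof.

\smallskip
\emph{Case 1: $M$ is an elementary abelian $\ell$-group.}
Let $E$ be the core of $MH_1$. Proposition~\ref{big}, applied to $H_1$, gives
$g(E)\le1$. Also $E=M(E\cap H_1)$.

We claim that $E$ centralizes $M$. If $W\le H_1$, then
$E\cap H=W(E\cap H_1)=E\cap H_1$. This group lies in each of its conjugates by
elements of $S$, so it is normal in $G$. Hence it is trivial and $E=M$. If
$W\not\le H_1$, then $W/(W\cap H_1)$ is a nontrivial section of $M$. It is
centralized by $H_1$, since $W$ and $H_1$ are normal in $H$, and so it is
centralized by $E$. By Clifford's theorem $M$ is a semisimple $E$-module, so
$C_M(E)\ne1$. Minimality of $M$ gives $C_M(E)=M$, proving the claim.

Thus $G/E$ acts irreducibly on $M$. We apply Lemma~\ref{flat} to its subgroup
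$MH_1/E$, noting that a normal $\ell$-subgroup of $G/E$ acts trivially on $M$.
This produces a normal subgroup $H^*$ of bounded index in $H$ such that one of
the following holds:
\begin{enumerate}
\item[(a)] $H^*$ centralizes $M$; or
\item[(b)] $p$ is positive and bounded, $p\ne\ell$, and $H^*$ acts on $M$
through an elementary abelian $p$-group.
\end{enumerate}

Consider the $\F_\ell[H]$-module $V=M/W$. For a submodule $U/W$, the kernel of
the action of $H$ on $U/W$ is
\[
J_U=\bigcap_{u\in U}uHu^{-1}.
\]
This group is normalized by $U$, and $J_U\cap M=W$. We show that
$[H\col J_M]$ is bounded. In case (a) this is clear. In case (b), the module $V$
is semisimple over $H^*$, its irreducible constituents have dimension less than
$p$, and $H^*$ acts on each of them through a group of order at most $p$. So
$[H\col J_U]$ is bounded whenever $\dim U/W$ is bounded, and it suffices to
bound $\dim V$.

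Suppose $\dim V$ is large. Take an $H^*$-submodule of dimension between $4$ and
$p+3$, and let $U/W$ be the sum of its $H$-translates. This has bounded
dimension. Take an $H^*$-stable complement to $U/W$, and let $U'/W$ be the
intersection of its $H$-translates. This has bounded codimension. By
Lemma~\ref{genus}(1), the number $g(J_U)$ is bounded, whereas
$[U'J_U\col J_U]=[U'\col W]$ is large. So $g(U'J_U)\le1$. But $U$ normalizes
$U'J_U$, and $U\cap U'J_U=W$. Thus $U/W$ acts faithfully on a field of genus at
most one. This is impossible, since $\dim U/W\ge4$ and $\ell\ne p$.

So $[H\col J_M]$ is bounded, and hence so is $g(J_M)$. Since $M$ normalizes
$J_M$ and $[MJ_M\col J_M]=n$ is large, Lemma~\ref{genus}(3) gives
$g(J_M)\le1$. Therefore $g(H)\le1$.

\smallskip
\emph{Case 2: $M=T_1\times\dots\times T_k$, with each $T_i$ isomorphic to a
nonabelian simple group $T$.}
Let $I$ be the set of $i$ with $T_i\not\le H$. It is stable under $H$, and
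$n\le|T|^{|I|}$. We first show that
\begin{equation}
\label{log}
|I|\le2\log_2n.
\end{equation}
Choose a minimal $I'\subseteq I$ such that $W\prod_{i\in I'}T_i=M$. Adjoining
these factors to $W$ one at a time enlarges the group at each step, so
$n\ge2^{|I'|}$. The group $W$ projects onto $M'=\prod_{i\in I\setminus I'}T_i$,
so $W\cap M'$ is normal in $M'$. It contains no $T_i$, so it is trivial, and
$n\ge|M'|\ge2^{|I|-|I'|}$. This proves \eqref{log}.

Next, for $i\in I$ we have
\begin{equation}
\label{cent}
C_H(T_i)=\bigcap_{t\in T_i}tHt^{-1}.
\end{equation}
Indeed, the right side is a group $J$ which contains $C_H(T_i)$ and is
normalized by $T_i$. If some $h\in J$ does not centralize $T_i$, then for
some $t\in T_i$ the commutator $[h,t]\in J\cap M$ has nontrivial $i$-th
coordinate. Taking a further commutator with $T_i$ shows that
$J\cap T_i\ne1$. Then $T_i\le J\le H$, a contradiction.

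Suppose that $I$ contains distinct $i,j$. Put $L=C_G(T_iT_j)$ and
$J=L\cap H$. By \eqref{cent}, $J$ is an intersection of conjugates of $H$, and
\[
[H\col J]\le|I|^2|\Aut(T)|^2\le|I|^2|T|^4,\qquad
[L\col J]\ge[L\cap M\col L\cap W]\ge n/|T|^2.
\]
The group $T_i\times T_j$ acts faithfully on $\Omega^L$, so $g(L)\ge2$. By
Lemma~\ref{genus} and \eqref{log},
\[
n/|T|^2<g(J)<(\gamma+1)(2\log_2n)^4|T|^8.
\]
As $n$ is large, this gives $n\le|T|^{11}$. The same inequality is trivial when
$|I|=1$.

In all cases, then, $|T|$ is large. By Lemma~\ref{basic}(3), $T$ is not a
section of $H$, and $|W|$ has no prime factor greater than $d$.
Lemma~\ref{primes} now gives $n\ge|T|^{k/3}$, so $k\le33$. By
Lemma~\ref{basic}(2), the group $R=N_H(T_1)/C_H(T_1)$ has bounded valency in
the almost simple group $N_G(T_1)/C_G(T_1)$. Proposition~\ref{almost}(2) gives
$|R|\le|T|^{1/10}$. Put $J=C_H(T_1)$. Then $[H\col J]\le33|T|^{1/10}$, so
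\[
g(J)<33^2(\gamma+1)|T|^{1/5}
\]
by \eqref{cent} and Lemma~\ref{genus}(1). Hence $[T_1J\col J]=|T|$ exceeds
$75\,g(J)^4$. Therefore $g(J)\le1$, and so $g(H)\le1$.
\end{proof}

\section{The Structure Theorem}
\label{sec main}

\begin{theorem}
\label{main}
Let $G$ be a finite group of automorphisms of a function field $\Omega$ over an
algebraically closed field of any characteristic. Suppose that $H\le G$ has
valency at most $d$, and that $g(H)\le\gamma$. There is a computable $B$,
depending only on $d$ and $\gamma$, such that either $[G\col H]\le B$ or $G$
has a normal subgroup $M$ with
\[
[MH\col H]\le B\qquad\text{and}\qquad g(M)\le1.
\]
\end{theorem}

\begin{proof}
Take $B=B_0B_1$, with $B_0$ and $B_1$ as in Propositions~\ref{big}
and~\ref{minimal}. Let $M_0$ be maximal among the normal subgroups of $G$ such
that $[M_0H\col H]<B_0$. Then $M_0$ is the core of $M_0H$. If $M_0=G$ we are
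done, so let $M_1/M_0$ be a minimal normal subgroup of $G/M_0$.

If $[M_1H\col M_0H]\ge B_1$, we apply Proposition~\ref{minimal} to the groups
$M_0H/M_0\le G/M_0$ acting on $\Omega^{M_0}$. This gives $g(M_0)\le1$, so we
take $M=M_0$. Otherwise $B_0\le[M_1H\col H]<B_0B_1$, and by
Proposition~\ref{big} we can take $M$ to be the core of $M_1H$.
\end{proof}

\begin{remark}
Let $X\to X'$ be a separable cover of curves with monodromy group $G$ and point
stabilizer $H$. The components of $X\times_{X'}X$ correspond to the double
cosets of $H$. So a symmetric union of components which contains the diagonal,
has degree at most $d$ over $X$, and generates the whole equivalence relation
is the same thing as a set $S$ in the definition of valency. Thus
Theorem~\ref{main} applies to the finitary self-correspondences of \cite{Bel}.
The use of normal quotients to study graphs of bounded valency is due to
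Praeger; see \cite{PSV}.
\end{remark}

For intersections of subfields we can say more.

\begin{theorem}
\label{fields}
In the situation \eqref{setup}, suppose that $F$ has genus at most $\gamma$ and
$\sum_{i\ge1}[F\col F_i]\le d$. Then either $[F\col F_0]$ is bounded, or there
is a normal subgroup $M$ of $G$ such that $g(M)\le1$ and both $[MH\col H]$ and
$[MH\col M]$ are bounded. If moreover $G/M=P\rtimes C$ is affine, then $|C|$ is
bounded, and $P$ has bounded dimension over $\F_p$ when $p>0$.
\end{theorem}

\begin{proof}
Take $M$ as in Theorem~\ref{main}, and replace it by the core of $MH$. Write
$\Gbar$, $\Hbar$, $\Abar_i$ for the images in $G/M$. If $|\Hbar|$ is not
already bounded by Lemma~\ref{flat}, then $\Gbar=P\rtimes C$ and the image of
$\Hbar$ in $C$ has order at most $d$. The cyclic group $C$ is then generated by
the images of the $\Abar_i$, which have order at most $d^2$. So $|C|$ is
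bounded, and Lemma~\ref{basic}(4) bounds $|\Hbar|$ in this case too.

Thus the groups $\Abar_i$ have bounded order. If $\Gbar$ is affine, it follows
that $|C|$ is bounded, and that $\Gbar$ is generated by boundedly many maps
$x\mapsto a_jx+b_j$. When $p>0$, the group $P$ lies in the span of the $b_j$
over $\F_p(C)$, a field of degree at most $|C|$ over $\F_p$.
\end{proof}

\begin{example}
Genus one is needed in Theorem~\ref{fields}. Let $F$ be the function field of
an elliptic curve with a point $t$ of order $n$, and let $F_1$ and $F_2$ be
fixed by $z\mapsto-z$ and $z\mapsto t-z$. Then $[F\col F_0]=2n$.
\end{example}

When $F$ is rational, genus one does not occur in an essential way.

\begin{proof}[Proof of Theorem~\ref{intro1}]
Put $F=K(x)$ and $F_i=K(f_i)$. In the notation of Lemma~\ref{reduce}(2), if the
conclusion holds for $E_1$ and $E_2$ then it holds for $F_1$ and $F_2$: replace
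$\psi$ by $\psi^{p^t}$, and raise the coefficients of $\phi$ and $\theta$ to
the power $p^t$. So assume $F/F_0$ is separable.

If $[F\col F_0]$ is bounded then we are in case 1. Otherwise we use
Theorem~\ref{fields} and the notation of its proof, and we may assume that
$|\Gbar|$ is large. Recall that $\Gbar=\langle\Abar_1,\Abar_2\rangle$, where
the $\Abar_i$ have bounded order and contain $\Hbar$. By L\"uroth's theorem,
$\Omega^{MH}=K(\psi)$ for some $\psi\in K(x)$ of bounded degree, and $F_0$ is
generated by $\phi(\psi)$ for some rational function $\phi$.

Suppose $\Omega^M$ is the function field of a curve $Y$ of genus one. Since
$Y/\Hbar$ has genus zero, some $\eta\in\Hbar\setminus\{1\}$ fixes a point $o$,
which we take as origin. Put $w=\sum_{b\in\Abar_i}b(o)$. Each $a\in\Abar_i$ has
the form $z\mapsto\alpha(z)+a(o)$ with $\alpha\in\Aut(Y,o)$, and summing over
$z=b(o)$ gives
\[
w=\alpha(w)+|\Abar_i|\cdot a(o).
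\]
For $a=\eta$ this says that $w$ is killed by the isogeny $1-\eta$, which has
degree at most $4$. So $12w=0$, and hence $12|\Abar_i|\cdot a(o)=0$ for every
$a\in\Abar_i$. Thus the $\Gbar$-orbit of $o$ lies in the group of points killed
by $12|\Abar_1||\Abar_2|$. This bounds $|\Gbar|$, contrary to assumption.

So $g(M)=0$, and $\Gbar$ appears in Dickson's list. If it is $\PSL_2(q)$ or
$\PGL_2(q)$ then we are in case 4, with $\deg(\theta)=|\Hbar|$.

Suppose $\Gbar$ is dihedral. If $\Hbar\ne1$ then, having trivial core, it is
generated by a reflection. Each $\Abar_i$ is then generated by this reflection
and a rotation of bounded order, which bounds $|\Gbar|$. So $\Hbar=1$ and
$\Omega^M=K(\psi)$. For a suitable choice of $\psi$ we are in case 2.

Finally, suppose $\Gbar$ is affine. Since $|\Gbar|$ is large, the last
assertion of Theorem~\ref{fields} shows that $P\ne1$ and that $p$ is large. So
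$a_i=|\Abar_i|$ is prime to $p$, and $\Abar_i$ is a cyclic group fixing a point
of the affine line. No such point is fixed by $\Gbar$. Hence both $\Abar_i$ are
nontrivial and their fixed points differ, so
$\Hbar\le\Abar_1\cap\Abar_2=1$. Thus $\Omega^M=K(\psi)$, and $a_i$ divides
$[A_i\col H]=\deg(f_i)$. We can choose $\psi$ so that the fixed fields of
$\Abar_1$ and $\Abar_2$ are $K(\psi^{a_1})\subseteq F_1$ and
$K((\psi-1)^{a_2})\subseteq F_2$. Their intersection is $F_0$, so by
\cite[Prop.~4.2]{BWZ} we are in case 3.
\end{proof}

\section{Finitely Generated Fields}
\label{sec fg}

The following result implies Theorem~\ref{intro2}.

\begin{theorem}
\label{fg}
Let $K$ be a finitely generated field, and let $F$ be a function field over $K$
of geometric genus at most $\gamma$. Let $F_1,\dots,F_m$ be subfields
containing $K$, with $\sum_i[F\col F_i]\le d$ and with intersection $F_0$. If
$F_0\ne K$, then $[F\col F_0]$ is at most a computable function of $K$, $d$ and
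$\gamma$. If $K=\F_q$ then it is at most $q^c$, where $c$ depends only on $d$
and $\gamma$. There is an algorithm which decides whether $F_0=K$.
\end{theorem}

We need one known fact about elliptic curves.

\begin{lemma}
\label{torsion}
Let $K$ be finitely generated. The order of the torsion subgroup of an elliptic
curve over an extension of degree at most $D$ of $K$, or of the perfect closure
of $K$, is at most a computable function of $K$ and $D$.
\end{lemma}

\begin{proof}
Since $K^{1/p^j}\cong K$, it suffices to treat extensions of $K$. For finite
fields use Hasse's bound, and for number fields use Merel's theorem
\cite{Merel} in the effective form due to Parent \cite{Parent}. Otherwise $K$
is finite over some $k(t)$. If the $j$-invariant is transcendental over $k$,
the assertion follows from Poonen's explicit lower bounds for the gonality of
modular and Igusa curves \cite{Poonen}. If it is algebraic over $k$, then after
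an extension of degree at most $24$ the curve and its torsion points are
defined over an extension of $k$ of bounded degree. We then use induction on
the transcendence degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fg}]
Suppose $F_0\ne K$. By Lemma~\ref{reduce} we may replace $K$ by its perfect
closure and assume $F/F_0$ is separable. Apply \eqref{setup} and
Theorem~\ref{fields} to $F\Kbar/F_0\Kbar$. We need only bound the order of
$\Gbar=G/M$. Since $|\Hbar|$ is bounded and $\Hbar$ has trivial core,
Lemma~\ref{basic}(1) shows that $H_r\le M$ for some bounded $r$.

The extension $\Omega/F$ is Galois, and its group normalizes $G$, $H$ and $S$.
Let $\Gamma$ be the subgroup of those $\sigma\in\Gal(\Omega/F)$ such that
$\sigma y\sigma^{-1}H=yH$ for all $y\in S^{r+1}$. It has bounded index, and
$\Gamma\cap G=H_{r+1}$. For $\sigma\in\Gamma$, $s\in S$ and $y\in S^r$ we have
\[
(\sigma s\sigma^{-1})yH=\sigma(sy)\sigma^{-1}H=syH,
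\]
so $s^{-1}\sigma s\sigma^{-1}\in H_r\le M$. Thus conjugation by $\sigma$ is
trivial modulo $M$ on a generating set of $G$. It follows that $\Gamma$
normalizes $M$ and centralizes $\Gbar$. Since $M\Gamma\cap G=M$, the fixed
field of $M\Gamma$ is the function field of a curve $Y$ over an extension $K'$
of $K$ of bounded degree, with $\Kbar(Y)=\Omega^M$. The group $\Gbar$ acts
faithfully on $Y$ by $K'$-automorphisms.

If $Y$ has genus one, then $|\Gbar|$ is at most $24$ times the order of the
torsion subgroup of the Jacobian of $Y$ over $K'$, and Lemma~\ref{torsion}
applies. If $Y$ has genus zero, then after a quadratic extension of $K'$ we
have $\Gbar\le\PGL_2(K')$. For $K=\F_q$ we get $|\Gbar|\le q^c$ in both cases.
For general $K$ and genus zero, an element of $\PGL_2(K')$ of order $n$ prime
to $p$ gives a primitive $n$-th root of unity of degree at most $2$ over $K'$.
So $n$ is bounded in terms of $K$, $d$ and $\gamma$. By Dickson's list this
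bounds $|\Gbar|$ unless $\Gbar$ is affine, and the affine case is covered by
Theorem~\ref{fields}.

It remains to give the algorithm. Let $\overline F$ be an algebraic closure of
$F$, and let $\Sigma_0$ consist of the inclusion $F\to\overline F$. Let
$\Sigma_{j+1}$ be the set of embeddings $F\to\overline F$ which agree on some
$F_i$ with a member of $\Sigma_j$. These sets are finite and increasing, and
can be computed by factoring polynomials. All their members fix $F_0$. So if
$|\Sigma_j|$ ever exceeds the bound just proved, then $F_0=K$.

Otherwise $\Sigma_j=\Sigma_{j+1}$ for some $j$. This set then consists of the
restrictions to $F$ of the elements of the group generated by the groups
$\Aut(\overline F/F_i)$. For $z\in F\setminus K$, the coefficients of
$\prod_{\sigma\in\Sigma_j}(X-\sigma(z))$ are fixed by each
$\Aut(\overline F/F_i)$, and are not all constant. Some power of each
coefficient lies in $F_0$, so $F_0\ne K$.
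\end{proof}

\begin{remark}
This procedure is the fiber-finding algorithm of \cite[\S6]{BWZ}, started at a
generic point. Theorem~\ref{fg} supplies the rule for when to stop.
\end{remark}

\section{Polynomials}
\label{sec poly}

Let $f_1,f_2\in K[x]$ have degrees $n_1,n_2>1$, where $p>0$, and put
$L=\lcm(n_1,n_2)$. By \cite[Thms.~2.1, 3.1 and 4.1]{BWZ}, if
$K(f_1)\cap K(f_2)\ne K$ then this field is generated by a polynomial $h$ of
degree $Lp^s$, and this degree is unchanged on passing to $\Kbar$.

\begin{theorem}
\label{poly}
The exponent $s$ is bounded in terms of $n_1$ and $n_2$. If $p$ is large in
terms of $n_1$ and $n_2$, then $f_1$ and $f_2$ have a common composite if and
only if at least one of the following holds:
\begin{enumerate}
\item[\rm 1.] they have a common composite of degree $L$, so that they are
described by \cite[Thm.~5.1]{BWZ}; or
\item[\rm 2.] there are a nonconstant $\psi\in\Kbar[x]$ and divisors $a_i>1$
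of $n_i$ such that $\psi^{a_1}\in\Kbar[f_1]$ and
$(\psi-1)^{a_2}\in\Kbar[f_2]$.
\end{enumerate}
For such $p$, if $s>0$ then we can choose $\psi$, $a_1$ and $a_2$ so that
$(\psi^{p^s}-\psi)^e$ is a minimal common composite over $\Kbar$, where
$e=\lcm(a_1,a_2)$ and $s=\ord_e(p)$.
\end{theorem}

\begin{proof}
We may assume $K=\Kbar$. Suppose there is a common composite, and apply
Theorem~\ref{intro1} with $d=\max(n_1,n_2)$. Since $K(h)=K(\phi\circ\psi)$ and
$h$ is a polynomial, $\phi$ is totally ramified at $\psi(\infty)$.

In case 2 of Theorem~\ref{intro1}, the ramification indices of $\phi$ are $1$,
$2$ or $n$, so total ramification forces $n=1$. In case 4, the set
$\theta^{-1}(\psi(\infty))$ is an orbit of $\PSL_2(q)$ or $\PGL_2(q)$ on the
projective line. Such an orbit has at least $q$ points, so $q\le B$. Thus
$\deg(h)$ is bounded unless we are in case 3. In case 3 we have
$\deg(h)=e\,p^{\ord_e(p)}\deg(\psi)$, with $e\mid L$ and $\deg(\psi)\le B$. So
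$s$ is always bounded.

Now let $p$ be large and $s>0$. Then we must be in case 3, and $p$ does not
divide $e\deg(\psi)$, so $s=\ord_e(p)$. The only totally ramified point of
$(x^q-x)^e$ is $\infty$. Hence $\psi(\infty)=\infty$, and $\psi$ is totally
ramified there, so it is a polynomial. Since $K(f_i)\cap K[x]=K[f_i]$, the
second condition holds.

Conversely, suppose the second condition holds. By \cite[Prop.~4.2]{BWZ}, the
polynomials $x^{a_1}$ and $(x-1)^{a_2}$ have a common composite. Substituting
$\psi$ into it gives a common composite of $f_1$ and $f_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro3}]
For large $p$, Theorem~\ref{poly} shows that $s=0$ or $s=\ord_e(p)$ for some
$e\mid L$. So $s\le\ord_L(p)$. Equality holds for $x^{n_1}$ and $(x-1)^{n_2}$,
by \cite[Prop.~4.2]{BWZ}.
\end{proof}

\begin{example}
For all large $p$, we have $N(2,3,p)=6p$ if $p\equiv1\pmod3$, and
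$N(2,3,p)=6p^2$ if $p\equiv2\pmod3$.
\end{example}

\end{document}
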